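# When the Birkhoff normal form converges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether convergence of the Birkhoff normal form forces integrability. At a Diophantine invariant torus with definite torsion it does, in every dimension. At an irrational elliptic fixed point of an area-preserving map, a convergent nonlinear normal form forces analytic integrability on a punctured neighbourhood, with no arithmetic condition. The puncture cannot be removed in general. As an application, the normal forms of the Hénon map and the standard map diverge for every irrational rotation number.

## 1. Introduction

Canonical perturbation theory produces two formal series, a normalizing transformation and a normal form. Nikolaev [N] gives closed formulas for both and leaves their convergence aside. Convergence of the transformation means integrability. We determine what convergence of the normal form alone means in two basic settings.

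Write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $T_B(\theta,I)=(\theta+2\pi\nabla B(I),I)$. Let $F$ be a real analytic symplectic germ of one of the following types.

* **Torus.** $F(\theta,I)=(\theta+2\pi\omega+O(I),\,I+O(I^2))$ near $\mathbb T^d\times\{0\}$, with $(\omega,1)$ Diophantine.
* **Elliptic point.** $F(z)=e^{2\pi i\omega}z+O(|z|^2)$ near $0\in\mathbb R^2$, with $\omega$ irrational. Here $z=\sqrt I e^{i\theta}$.

Then $F$ is formally symplectically conjugate to $T_B$ for a unique formal series $B(I)=\omega\cdot I+O(I^2)$, its Birkhoff normal form.

### Previous results

Siegel [S] proved that the transformation generically diverges. Eliasson asked whether $B$ itself can diverge. Pérez-Marco [PM] showed that, for fixed $\omega$, it either always converges or generically diverges. Gong [G] gave divergent examples with Liouville frequencies. Krikorian [K] and Fayad [F] proved generic divergence for all nonresonant frequencies.

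Krikorian [K, §1.1] asked whether a convergent nondegenerate normal form with Diophantine frequency implies analytic integrability. De la Llave and Saprykina [LS] conjectured this for Hamiltonians near a torus when $B''(0)$ is invertible. The best results I know are these.

* The implication holds if $B$ is linear and $\omega$ is Diophantine. For flows, $B$ may be any function of $\omega\cdot I$ (Rüssmann [R], Bruno [Br]).
* It holds for flows if $\omega=0$ and $B$ exists and is a function of its nondegenerate quadratic part [LS].
* It can fail at higher-dimensional tori with degenerate $B''(0)$ (Farré–Fayad [FF]).
* For planar twist maps, convergence of $B$ implies that the complement of the invariant circles has much smaller measure than it generically has [K].

### New results

**Theorem A.** *In the torus setting, suppose that $B''(0)$ is definite. Then $B$ converges if and only if $F$ has a convergent symplectic normalization. The same holds for a real analytic autonomous Hamiltonian $\omega\cdot I+O(I^2)$ if $\omega$ is Diophantine and $B''(0)$ is definite on $\omega^\perp$.*

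For annulus maps the hypothesis is the twist condition. For two degrees of freedom it is isoenergetic nondegeneracy.

**Theorem B.** *At an elliptic point with any irrational $\omega$, suppose that $B$ converges and is not linear.*

1. *On a punctured neighbourhood of $0$, $F$ is conjugate to $T_B$ by a real analytic area-preserving diffeomorphism. In particular, this neighbourhood is foliated by invariant analytic circles.*
2. *If moreover $F(-z)=-F(z)$ and $B''(0)\ne0$, then $F$ has a convergent normalization.*

**Theorem C.** *Every convergent nonlinear real series $B=\omega I+O(I^2)$ with $\omega$ irrational is the normal form of a real analytic area-preserving germ that has no nonconstant analytic first integral at $0$. All normalizations of this germ diverge.*

These theorems settle Krikorian's question for planar maps. The answer is yes at an invariant circle, yes off an elliptic point, and no at the point itself.

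**Corollary D.** *The Birkhoff normal form at the origin diverges, whenever $\omega$ is irrational, for*

* *the Hénon map $x_{j+1}+x_{j-1}=2\cos(2\pi\omega)x_j+x_j^2$;*
* *the standard map $x_{j+1}+x_{j-1}=2x_j-\kappa\sin x_j$, where $\kappa=2-2\cos2\pi\omega$.*

**Definiteness cannot be replaced by invertibility in Theorem A.** In the spirit of [FF], take
$$H=\omega\cdot I+I_1I_3+I_2I_4+I_3^2f(\theta_1,\theta_2),$$
where $f$ is analytic, has mean zero, and has all other Fourier coefficients nonzero. Functions of $(\theta_1,\theta_2,I_3,I_4)$ Poisson commute, so solving one linear equation removes $f$ formally. Thus $B=\omega\cdot I+I_1I_3+I_2I_4$. But whenever $I_3\ne0$ and $(\omega_1+I_3,\omega_2+I_4)$ is resonant, $(I_1,I_2)$ drifts linearly along some orbits. So no normalization converges.

Resonant equilibria and higher-dimensional elliptic points are not treated here.

### Method

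Theorem A rests on a positivity property. In a suitable flux of the second-order term of the normal form, all resonances give real poles whose residues have the same sign, so they cannot cancel. Theorem B adds a quasianalyticity argument based on counting poles.

Several tools are borrowed. Iteration on the order of vanishing follows [R, Br, LS]. Complex frequencies are used in [CMS], and potential theory is applied to $B$ in [K]. The moving frame in §5 is that of [LGJV]. Berger [Be] constructs analytic symplectic maps by deforming a complex structure, as we do in §6.

## 2. Standard facts

Hamiltonians are real, $2\pi$-periodic and continuous in $t$, and holomorphic in the phase variables on a fixed complex neighbourhood. We use $\dot\theta=H_I$, $\dot I=-H_\theta$ and $\{f,g\}=f_\theta\cdot g_I-f_I\cdot g_\theta$. The mean over $(\theta,t)$ is $\langle\cdot\rangle$.

**Suspension.** In both settings, $F$ is the time-$2\pi$ map of such a Hamiltonian. To see this, factor out the rotation by $2\pi\omega$ and conjugate the remaining map by the dilations $I\mapsto uI$, or $z\mapsto uz$, for $0<u\le1$. This gives a symplectic isotopy that extends analytically to the identity at $u=0$. Its vector field vanishes on the torus or point, so it is Hamiltonian. Reparametrize the isotopy to be stationary near its endpoints, and restore the rotation.

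The resulting Hamiltonian has normal form $B$. It is even if $F$ is odd.

**Uniqueness (U).** Let $F=(\theta+2\pi(\omega+AI),I)+O(I^2)$, with $A$ invertible and $(\omega,1)$ rationally independent. Fix $c\in\mathbb R^d$. A formal series in $\rho$ with smooth coefficients that solves
$$F(K(\theta,\rho))=K(\theta+2\pi(\omega+\rho c),\rho),\qquad K(\theta,0)=(\theta,0),$$
is unique up to a shift $\theta\mapsto\theta+\beta(\rho)$.

Indeed, shift so that $K^\theta-\theta$ has mean zero; we call such a solution *centred*. The lowest-order difference $(v,w)$ of two centred solutions satisfies $w(\theta+2\pi\omega)=w(\theta)$ and $v(\theta+2\pi\omega)-v(\theta)=2\pi Aw$. Hence $w=0$, and then $v=0$.

**KAM theorem** ([P]; see [KP] for the passage to maps). In the torus setting with $B''(0)$ invertible, every neighbourhood of the torus contains analytically embedded invariant tori on which $F$ is a translation, for a set of frequency vectors of positive measure.

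## 3. The positivity argument

Consider
$$H=\omega\cdot I+\varepsilon\big(E(I)+f(\theta,I,t)\big),\qquad 0<\varepsilon\le1,$$
with $(\omega,1)$ rationally independent, $E=O(I^2)$ and $f=O(I^5)$. Assume that $E''(0)\ge1/C_0$, and that $|E|,|f|\le C_0$ for $|\operatorname{Im}\theta|,|I|<1/C_0$. Constants in Steps 1–5 below depend only on $d$ and $C_0$. In particular, they do not depend on $\omega$ or $\varepsilon$.

A linear symplectic change, which alters only the period lattice, makes $E''(0)$ the identity. Let $S$ be the unit sphere of $\mathbb R^d$, with counting measure if $d=1$. Define polar coordinates $(\tau,c)$, with $c\in S$, by
$$\nabla E(I)=\rho c,\qquad E(I)=\tau^2/2 .$$
Then $\rho=\rho(\tau,c)=\tau+O(\tau^2)$ and $I(\tau,c)$ extend analytically to small complex $\tau$. We have $dI=\tau^{d-1}w(\tau,c)\,d\tau\,dc$ with $w=1+O(\tau)$, and
$$\partial_I=\frac\rho\tau\,c\,\partial_\tau+\frac1\rho E''(I)\big(\partial_c-c\,(c\cdot\partial_c)\big).\tag{1}$$

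**Proposition 1.** *Suppose that a formal time-periodic Hamiltonian transformation, with generator $O(I^2)$, conjugates $H$ to $\omega\cdot I+\varepsilon E$. Let $F$ be the time-$2\pi$ map of $H$.*

*(a) There are $r_*=r_*(d,C_0)>0$ and a map*
$$\Phi(\theta,\tau,c)=\big(\theta+O(\tau^4),\,I(\tau,c)+O(\tau^5)\big)$$
*that is smooth in real $(\theta,c)$, bounded and holomorphic in $|\tau|<r_*$, and real for real $\tau$. For real $\tau$ it satisfies*
$$F(\Phi(\theta,\tau,c))=\Phi(\theta+2\pi(\omega+\varepsilon\rho c),\tau,c).$$
*If $d=1$, then $\Phi(\cdot,\cdot,c)$ is a symplectic embedding in the variables $(\theta,I)$.*

*(b) If $(\omega,1)$ is Diophantine, then $\Phi(\cdot,\cdot,c)$ is real analytic on $\mathbb T^d\times(-r_*,r_*)$ for a set of $c$ of positive measure.*

**Proof.** Let $U(r,\delta)$ be the complex domain
$$|\operatorname{Im}\theta|<\delta,\qquad|\tau|<r,\qquad c\cdot c=1,\quad|\operatorname{Im}c|<\delta,\qquad t\in\mathbb T.$$
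Fix $r_0,\delta_0<1$ so small that on $U(4r_0,\delta_0)$ we have $|f|\le1$, $|\rho c|\le\frac12$, and $|\partial_\tau\rho-1|,|w-1|\le\frac1{10}$.

Let $\mathcal P$ be the space of real formal series $\sum_{j\ge2}\tau^jf_j(\theta,c,t)$ in which $f_j$ is a polynomial in $c$ of degree at most $3j-4$. Coefficients are smooth in $\theta$ and continuous in $t$; for generators they are $C^1$ in $t$.

Give $c$ weight $1$ and $\tau$ weight $-3$, so that $\mathcal P$ consists of the series of weight at most $-4$. The equation $E=\tau^2/2$ shows that $\rho/\tau$ has weight at most $0$. Hence $I$ has weight at most $-2$, and (1) raises weights by at most $4$. So $\mathcal P$ contains all power series that are $O(I^2)$ and is closed under the Poisson bracket. The bracket of series of orders $j$ and $j'$ in $\tau$ has order at least $j+j'-1$.

Put
$$\mathcal D=\varepsilon^{-1}(\partial_t+\omega\cdot\partial_\theta)+\rho\,c\cdot\partial_\theta .$$
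The time-one map of a generator $g$, with flow $\phi^s$ at frozen $t$, replaces $f$ by
$$f_+=f\circ\phi^1-\int_0^1(\mathcal Dg)\circ\phi^s\,ds.\tag{2}$$

Our inductive hypothesis is the following.

> $(*)_{m,r,\delta}$: $f$ is holomorphic on $U(r,\delta)$ and $|f|\le1$ there. Its Taylor series lies in $\mathcal P$ and is $O(\tau^m)$. Some formal generator $G\in\mathcal P$ transforms $f$ into $0$.

It holds initially for $(5,r_0,\delta_0)$. Assume it for some $m\ge5$, $r\le r_0$ and $\delta\le\delta_0$.

**Step 1. The second-order identity.** Generators independent of $(\theta,t)$ preserve the normal form. Composing with them order by order, using the Baker–Campbell–Hausdorff formula, we arrange that $\langle G\rangle=0$. Then $G=O(\tau^m)$, since a leading term of lower order would have mean zero and be annihilated by $\partial_t+\omega\cdot\partial_\theta$.

Expanding (2) gives
$$0=f-\mathcal DG+\{f,G\}-\tfrac12\{\mathcal DG,G\}+O(\tau^{3m-2}).$$
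Since $\langle\{f,G\}\rangle=-\operatorname{div}_I\langle fG_\theta\rangle$, it follows that
$$\mathcal DG=f+O(\tau^{2m-1}),\qquad \operatorname{div}_I\langle fG_\theta\rangle=2\langle f\rangle+O(\tau^{3m-2}).\tag{3}$$

**Step 2. The flux.** Set $W=w\rho/\tau$ and
$$Q(\tau)=\int_S W\,\langle f\,c\cdot G_\theta\rangle\,dc .$$
Since $\nabla_I\tau=\rho c/\tau$, the series $\tau^{d-1}Q$ is the flux of $\langle fG_\theta\rangle$ through the level set of $\tau$. Apply the divergence theorem term by term to (3). Writing $[\tau^N]$ for the coefficient of $\tau^N$, we get
$$\big|[\tau^N]Q\big|=\frac2{N+d-1}\Big|[\tau^{N-1}]\int_Sw\langle f\rangle\,dc\Big|\le Cr^{-N}\qquad(1\le N\le3m-2).\tag{4}$$

For $\kappa=(k,l)$, let $f^\kappa(\tau,c)$ be the coefficient of $e^{i(k\cdot\theta+lt)}$ in $f$. Then $|f^\kappa|\le e^{-\delta|k|}$. Put $\lambda=(k\cdot\omega+l)/\varepsilon$. For real $c$ with $k\cdot c\neq0$, put $b=-\lambda/(k\cdot c)$, which is real and nonzero. By (3),
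$$i(k\cdot c)\,G^\kappa=\frac{f^\kappa}{\rho-b}+O(\tau^{2m-1}),\qquad 
Q=\int_S\sum_{k\ne0,\;l}\frac{Wf^\kappa f^{-\kappa}}{\rho-b}\,dc+O(\tau^{3m-1}).\tag{5}$$

**Step 3. The residues have one sign.** Fix a real $c$. Call $\kappa$ *inner* if $\rho(a,c)=b$ for some real $a$ with $|a|\le r(1-1/m)$.

Let $\varphi$ be holomorphic and bounded in $|\tau|<r$, and let $\|\varphi\|_1$ be its mean modulus on the boundary. We claim that, for $N\le3m$,
$$[\tau^N]\frac{\varphi}{\rho-b}=-\mathbf 1_{\rm inner}\,\frac{\varphi(a)}{\partial_\tau\rho(a)}\,a^{-N-1}+O\big(m\,r^{-N-1}\|\varphi\|_1\big).\tag{6}$$

If $|b|\ge2r$, this is Cauchy's estimate. Otherwise $b=\rho(a,c)$ for a unique real $a$ with $0<|a|<3r$. Write $\varphi/(\rho-b)=\tilde\varphi/(\tau-a)$. The Taylor coefficients of $\tilde\varphi$ satisfy $|\tilde\varphi_j|\le2r^{-j}\|\varphi\|_1$, and the left side of (6) equals
$$-\sum_{j\le N}\tilde\varphi_j\,a^{j-N-1}.$$
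If $\kappa$ is not inner, bound this sum term by term. If $\kappa$ is inner, complete it to $-\tilde\varphi(a)a^{-N-1}$ and bound the geometric tail. This proves (6).

Now take $n=\lfloor(3m-1)/2\rfloor$, $N=2n-1$ and $\varphi=Wf^\kappa f^{-\kappa}$. Since $a$ and $c$ are real,
$$\varphi(a)\,a^{-N-1}=W(a,c)\,|f^\kappa(a,c)|^2a^{-2n}\ge0 .$$
By Parseval's identity, the norms $\|\varphi\|_1$ sum over $\kappa$ to at most $C$. So (4), (5) and (6) give the key estimate
$$\int_S\ \sum_{\kappa\ \rm inner}|f^\kappa(a,c)|^2\Big(\frac ra\Big)^{2n}dc\le Cm.\tag{7}$$

**Step 4. Bounds on the generator.** Let $j\le n-2$, and write $G_j^\kappa=[\tau^j]G^\kappa$. Applying (6) with $\varphi=f^\kappa$ gives
$$r^{j+1}|(k\cdot c)G_j^\kappa|\le C\,\mathbf 1_{\rm inner}|f^\kappa(a,c)|\,|r/a|^{n-1}+Cme^{-\delta|k|}.$$
We also have
$$|f^\kappa(a,c)|\,|r/a|^{n-1}\le\big(|f^\kappa(a,c)|\,|r/a|^n\big)^{1-1/n}e^{-\delta|k|/n}.$$
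So (7) and Hölder's inequality yield
$$\|(k\cdot c)G^\kappa_j\|_{L^2(S)}\le Cm\,r^{-j-1}e^{-\delta|k|/n}.$$

The function $G_j^\kappa$ is a polynomial in $c$ of degree at most $3j$. By Bernstein's inequality on great circles, its modulus is at least half its maximum on some cap of radius $1/(6j)$. On a fixed fraction of that cap, $|k\cdot c|\ge|k|/(Cj)$. Therefore, for $k\ne0$,
$$|G^\kappa_j|\le m^Cr^{-j-1}e^{-\delta|k|/n}\tag{8}$$
on $S$. Every point of the complex sphere lies on a complexified great circle. Hence (8) also holds for $|\operatorname{Im}c|\le1/n$, with a larger $C$.

For each $k$, we use (8) for the $O(1+|k|)$ values of $l$ with $|k\cdot\omega+l|<\max(1,|k|)$. Recall that $G^{(0,0)}=0$. For the other values of $l$,
$$|\lambda+\rho\,k\cdot c|\ge\tfrac12|k\cdot\omega+l|\quad\text{on }U(r,\delta).$$
By (3), Cauchy–Schwarz and Parseval's identity in $t$, the sum of $|G_j^\kappa|$ over those $l$ is at most $Cr^{-j}e^{-\delta|k|}$.

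Put
$$m'=n-1,\qquad g=\sum_{j<m'}\tau^jG_j\in\mathcal P,\qquad\Lambda=\frac m{r\delta}.$$
Summing the estimates above gives $|g|\le\Lambda^C$ on $U(r,\delta/2n)$.

By (3), $\varepsilon^{-1}(\partial_t+\omega\cdot\partial_\theta)g$ is the part of order less than $m'$ of $f-\rho\,c\cdot g_\theta$. Consequently $\mathcal Dg=f+O(\tau^{m'})$. Moreover, on $U(r(1-1/m),\delta/4n)$, both $\mathcal Dg$ and the vector field of $g$ in the coordinates $(\theta,\tau,c)$ are bounded by $\Lambda^C$. By (1), that vector field is holomorphic and $O(\tau^{m-1})$.

**Step 5. Iteration.** Set
$$\sigma=\frac{C_1\log\Lambda}m,\qquad r'=re^{-2\sigma},\qquad\delta'=\frac\delta{16m}.$$
By the Schwarz lemma, $f$, $\mathcal Dg$ and the vector field are at most $\Lambda^Ce^{-(m-1)\sigma}$ on $U(re^{-\sigma},\delta/4n)$.

For a large fixed $C_1$, orbits starting in $U(r',\delta')$ therefore stay in this domain up to time one. Formula (2) gives $|f_+|\le1$ and $f_+=O(\tau^{m'})$. The formal conjugacy persists because $g\in\mathcal P$. So $f_+$ satisfies $(*)_{m',r',\delta'}$.

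Now iterate. Since $m'-4\ge\frac32(m-4)$ and $m'\le\frac32m$, the orders $m_i$ grow geometrically. Also
$$\log\Lambda_{i+1}\le(1+C/m_i)\log\Lambda_i+C\log m_i,$$
so $\log\Lambda_i=O(1+i^2)$. Thus $\sum\sigma_i\le C$, and all the radii exceed $3r_*$ for some $r_*(d,C_0)>0$.

For $|\tau|\le r_*$, the $i$-th transformation differs from the identity by $O(2^{-m_i})$, whereas $\delta_i^{-1}\le e^{C(1+i^2)}$. By Cauchy's estimates, the compositions converge with all derivatives in real $(\theta,c)$, uniformly in $|\tau|\le r_*$. The vector fields of the remainders tend to zero there. The limit at $t=0$ is the required $\Phi$.

If $d=1$, then $\Phi(\cdot,\cdot,c)$ is a $C^1$ limit of symplectic embeddings, so it is one too. This proves (a).

**Step 6. Analyticity.** For small $\tau>0$, the map $\Phi$ is close to the identity in the variables $(\theta,I)$. By a degree argument, its image together with $\{I=0\}$ covers a neighbourhood of $\{I=0\}$.

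Consider a nonresonant KAM torus through a point $\Phi(\theta_0,\tau,c)$. Its frequency is $\omega+\varepsilon\rho c$. Its parametrization agrees with a translate of $\Phi(\cdot,\tau,c)$ along a dense orbit, and hence everywhere. So, by the KAM theorem and Fubini's theorem, there is a positive-measure set of $c$ for which $\Phi(\cdot,\tau,c)$ is analytic for a positive-measure set of $\tau$.

Fix such a $c$. The Fourier coefficients of $\Phi-(\theta,0)$ are holomorphic and uniformly bounded in $|\tau|<r_*$. By countable additivity, they are $O(e^{-\eta|k|})$, for some $\eta>0$, uniformly on a compact real set of positive measure. The two-constants theorem then gives exponential decay in $k$, locally uniformly in the disc. This proves (b). ∎

## 4. Proofs of Theorems A and B(2)

**Theorem A for maps.** A convergent normalization clearly gives a convergent $B$. Conversely, suppose that $B$ converges. Replacing $F$ by $F^{-1}$ if necessary, assume $B''(0)>0$. After suspension and finitely many Birkhoff steps, Proposition 1 applies with $\varepsilon=1$ and $E=B-\omega\cdot I$.

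Express a formal normalization in the variable $x=\nabla E(I)$ and centre it. This gives a series $K=\sum_jK_j(\theta,x)$, where $K_j$ is a homogeneous polynomial of degree $j$ in $x$.

For $c$ as in Proposition 1(b), (U) shows that $K(\theta,\rho c)$ is the Taylor series of the centred version of the analytic map $\Phi(\cdot,\cdot,c)$. Hence there is a constant $C$ such that
$$|K_j(\theta,c)|\le C^j\qquad(j\ge1,\ |\operatorname{Im}\theta|<1/C)$$
for all $c$ in a set of positive measure.

The Remez inequality [BG] says that a polynomial of degree $j$, bounded by $1$ on a fixed positive-measure subset of the real unit ball, is bounded by $C^j$ on that ball. It is then bounded by a larger $C^j$ on the complex ball. Therefore $K$ converges.

The tori $K(\cdot,x)$ form an invariant analytic foliation. They are Lagrangian because they are formally so. Write them as graphs $I=J+\partial_\theta u(\theta,J)$. The generating function $\theta\cdot J+u$ gives symplectic coordinates in which $F$ preserves $J$, and so is in normal form.

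**Theorem A for flows.** Replace $H$ by $\gamma(\pm H+CH^2)$. Choose the sign and $C$ to make the Hessian of the normal form positive definite, and choose $\gamma>0$ to make $(\gamma\omega,1)$ Diophantine. Normalize the time-$2\pi$ map of this Hamiltonian. The function $H$ is invariant under that map, so it is constant on each nonresonant torus. Hence it depends only on the new actions. ∎

**Theorem B(2).** We may assume $B''(0)>0$. The suspension is even, so it is analytic in $(\theta,I)$ across $I=0$, and real for both signs of $I$. Its formal normalizing generators are even too, so they are power series in $I$. After finitely many Birkhoff steps, Proposition 1(a) applies. Take $c=1$.

By (U), the Taylor series of $\Phi$ is a formal normalization composed with a shift $\theta\mapsto\theta+\beta(I)$. It is therefore a formal area-preserving normalization in $(z,\bar z)$.

With $I=s^2$, the function $(\Phi^I)^{1/2}\exp(i\Phi^\theta)$ is holomorphic and bounded for small complex $s$, uniformly in real $\theta$. So the homogeneous part of degree $j$ of this normalization is at most $C^j$ on the unit circle. The series therefore converges. ∎

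## 5. Proof of Theorem B(1)

Without symmetry, the Hamiltonian is not real for $I<0$, and positivity fails there. Instead we show that nearby KAM circles inherit the normal form $B$, and we apply Proposition 1 at those circles.

Replacing $F$ by $F^{-1}$ if necessary, write $B'(I)=\omega+bI^p+\cdots$ with $b>0$. Put $M=32p$ and $m_0=30p$. After suspension and finitely many Birkhoff steps, $H=B(I)+O(|z|^{M+2})$.

Define the analytic function $I_s=b^{-1/p}s^2+\cdots$ by $B'(I_s)=\omega+s^{2p}$. Substitute $I=I_s(1+y)$ and divide $H$ by $I_s$. Up to a constant, the Hamiltonian becomes $(\omega+s^{2p})y+P$, where
$$P=s^{2p}h(y,s)+\sum_{n\ge M}s^nP_n(\theta,y,t).$$
Here $h=O(y^2)$ comes from $B$, and $h_{yy}(0,0)=p$. Each $P_n$ is a trigonometric polynomial in $\theta$ of degree at most $2n$, bounded by $C^n$ for $|y|\le\frac12$.

### 5.1. Lindstedt series with a complex frequency

Replace the frequency $\omega+s^{2p}$ by an independent parameter $\nu\in\mathbb C\setminus\mathbb Q$. Put $L=\partial_t+\nu\partial_\theta$. An invariant torus $(\theta+u,v)$ with frequency $\nu$ is a solution $Z=(u,v)$ of
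$$LZ=X(Z):=(P_y,-P_\theta)(\theta+u,v,t,s),\qquad\langle u\rangle=0.\tag{9}$$
Its action is $\alpha=\langle v(1+u_\theta)\rangle$.

For $Z=\sum s^nZ_n$, let $\|Z_n\|=\sum_k\sup_t|Z_{n,k}(t)|$, where $k$ indexes the Fourier modes in $\theta$. Then $\|Z\|_r=\sum r^n\|Z_n\|$ is a Banach algebra norm. Put
$$m_{i+1}=2m_i-2p,\qquad\Omega_i(\nu)=\min\{1,\ \operatorname{dist}(k\nu,\mathbb Z):1\le k\le4m_i\}.$$

**Lemma 2.** *Equation (9) has a unique formal solution $Z=O(s^{m_0})$ whose coefficients are trigonometric polynomials in $\theta$. The coefficient $Z_n$ has degree at most $2n$. Both $Z_n$ and $\alpha_n$ are meromorphic in $\nu$, and*
$$\|Z_n\|,\ |\alpha_n|\le\exp\Big(Cn\Big(1+\sum_{m_i\le n}\frac1{m_i}\log\frac1{\Omega_i(\nu)}\Big)\Big).\tag{10}$$
*Moreover, as a formal series in $s$,*
$$\sum_n\alpha_n(\omega+s^{2p})\,s^n=0.\tag{11}$$

**Proof.** *Existence.* On the Fourier mode $k\ne0$, the inverse of $L$ is convolution in $t$ with $e^{-ik\nu t}/(1-e^{-2\pi ik\nu})$, $0\le t<2\pi$. It is meromorphic in $\nu$, with norm at most $C/\min(1,\operatorname{dist}(k\nu,\mathbb Z))$. On the mode $k=0$, we integrate functions of mean zero.

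Averaging order by order in $s$ conjugates $\nu y+P$ to a series $\nu y+s^{2p}h+O(s^M)$ independent of $(\theta,t)$. Its frequency equals $\nu$ at a unique formal point $y=O(s^{M-2p})$. Transforming back and shifting $\theta$ gives a solution of (9). These operations preserve meromorphy and the bound on degrees.

*Linearization.* Let $m=m_i$, and split $Z=Z^{<m}+\Delta$ with $\Delta=O(s^m)$. Let $e$ be the part of $X(Z^{<m})$ of order at least $m$. Then
$$L\Delta=DX(Z)\Delta+e+O(s^{2m}).$$
Put
$$Y=\begin{pmatrix}1+u_\theta&0\\v_\theta&(1+u_\theta)^{-1}\end{pmatrix},\qquad\binom\xi\eta=Y^{-1}\Delta,\qquad\binom{e_1}{e_2}=Y^{-1}e .$$
The first column of $Y$ solves the variational equation, $\det Y=1$, and $DX$ has trace zero. Hence, modulo $s^{2m}$,
$$L\eta=e_2,\qquad L\xi=\Gamma\eta+e_1,\qquad\Gamma=\frac{P_{yy}(\theta+u,v,t,s)}{(1+u_\theta)^2}=s^{2p}(p+O(s)).\tag{12}$$
To this accuracy we may replace $Z$ by $Z^{<m}$ in $Y$ and $\Gamma$.

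The first equation determines $\eta-\langle\eta\rangle$. The mean of the second determines $\langle\eta\rangle$ modulo $s^{2m-2p}$. The second equation and the condition $\langle(1+u_\theta)\xi\rangle=0$ then determine $\xi$ to the same order. This proves uniqueness. The argument also works when $\nu$ is the formal series $\omega+s^{2p}$.

*Estimates.* Fix a small $c_0>0$. Suppose that $r_i\le c_0$ and
$$\|Z^{<m}\|_{r_i}+\|\partial_\theta Z^{<m}\|_{r_i}\le c_0(1-2^{-i}).$$
This holds for $i=0$ with $r_0=c_0$. Then $e$, $Y^{\pm1}$, $\Gamma$ and $s^{2p}/\langle\Gamma\rangle$, computed from $Z^{<m}$, have norm at most $C$. Only modes $|k|\le4m$ occur in (12). So the part of $Z$ with orders in $[m_i,m_{i+1})$, and its $\theta$-derivative, have norm at most $Cm_ir_i^{-2p}\Omega_i^{-2}$.

Shrinking the radius to $r_{i+1}$ multiplies this bound by $(r_{i+1}/r_i)^{m_i}$. We therefore recover the hypothesis with
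$$\log\frac1{r_{i+1}}\le\Big(1+\frac{2p}{m_i}\Big)\log\frac1{r_i}+\frac C{m_i}\log\frac{m_i}{\Omega_i}.$$
For $m_i\le n<m_{i+1}$ we have $\|Z_n\|,|\alpha_n|\le r_{i+1}^{-n}$. Since the $m_i$ grow geometrically, (10) follows.

*The identity.* A formal Birkhoff transformation of $H$ maps the circle $I=I_s$ to a formal invariant torus with frequency $\omega+s^{2p}$ and with $\alpha=0$. After a shift it solves (9). Uniqueness gives (11). ∎

### 5.2. The sum of (11) vanishes

Write $x=s^{2p}$ and $\nu=\omega+x$. Suppose that
$$\operatorname{dist}(k(\omega+x),\mathbb Z)\ge\frac{|x|^2}{40k^3}\qquad(1\le k\le4n).$$
Each fixed term of the sum in (10) stays bounded as $x\to0$, because $\omega$ is irrational. The terms with $i\ge i_0$ contribute at most $C+C2^{-i_0}\log(1/|x|)$. So the sum is $o(\log(1/|x|))$, uniformly in $n$. For small $x\neq0$ we obtain
$$\|Z_ns^n\|,\ |\alpha_ns^n|\le|s|^{n/2}.\tag{13}$$

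Let $\mathcal G$ be the set of small complex $x\ne0$ such that $\operatorname{dist}(k(\omega+x),\mathbb Z)\ge|x|^2/(10k^3)$ for all $k\ge1$. On $\mathcal G$, the series $Z$ converges for $|\operatorname{Im}\theta|\le1$, and it is $O(|s|^{m_0/2})$ there. The series
$$D(x)=\sum_n\alpha_n(\omega+x)s^n$$
converges too, and $|D|\le1$. Here we use the principal branch $s=x^{1/2p}$ in the closed upper half-plane.

Call a real $x\neq0$ *good* if $\operatorname{dist}(k(\omega+x),\mathbb Z)\ge x^2/k^3$ for all $k\ge1$. In the range $R\le|x|\le2R$, each $k$ excludes $O(kR+1)$ intervals of length $O(R^2k^{-4})$. So the points of this range that are not good have measure $O(R^2)$.

Fix a small disc $\mathbb D=\{|x-ir|<r\}$. On its closure $\operatorname{Im}x\ge|x|^2$, so $\overline{\mathbb D}\setminus\{0\}\subset\mathcal G$.

**Lemma 3.** *$D$ vanishes identically on $\mathbb D$.*

**Proof.** Fix a small $\eta>0$. For large $N$, choose $R\in[\eta/N,2\eta/N]$ such that $\pm R$ are good. Then the whole circle $|x|=R$ lies in $\mathcal G$. Put $\varrho=R^{1/2p}$ and
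$$D_N(s)=\sum_{n\le N}\alpha_n(\omega+s^{2p})s^n .$$
This function is meromorphic, and $|D_N|\le1$ on $|s|=\varrho$. By (11), it vanishes to order at least $N$ at $0$.

By (10), its poles occur only where $\omega+x$ is a rational with denominator $q\le4N$, and such a pole has order at most $CN/q$. Rationals with denominators in $[Q,2Q)$ are at least $1/(4Q^2)$ apart. So at most $1+8RQ^2$ of them lie within $R$ of $\omega$.

Let $q_{\min}$ be the least denominator of a rational within $R$ of $\omega$. It tends to infinity with $N$. Summing over dyadic $Q$, the number $J$ of poles $s_1,\dots,s_J$ in $|s|<\varrho$, counted with multiplicity, satisfies
$$J\le CN\big(q_{\min}^{-1}+RN\big)\le CN(\eta+o(1)).$$
The constant $C$ does not depend on $\eta$.

The maximum principle, applied to $s^{-N}D_N(s)\prod(s-s_j)$, gives
$$\log|D_N(s)|\le N\log\frac{|s|}\varrho+\sum_{j=1}^J\log\frac{2\varrho}{|s-s_j|}.$$
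Consider the arc of $\partial\mathbb D$ on which $R/4\le|x|\le R/2$ and $\operatorname{Re}x>0$. Each term of the last sum is nonnegative and has mean at most $C$ on this arc. So on at least half of the arc,
$$\log|D_N|\le-\frac{\log2}{2p}N+2CJ\le-c_1N$$
with $c_1>0$, provided $\eta$ is small and $N$ is large. By (13), the same bound holds for $D$, with a smaller $c_1$.

The arc has length at least $\eta/(4N)$. Hence the integral of $\log|D|$ over it is at most a negative constant independent of $N$. There are infinitely many disjoint arcs of this kind, so
$$\int_{\partial\mathbb D}\log|D|=-\infty.$$
A bounded holomorphic function on a disc with this property is zero. ∎

### 5.3. Conclusion

Let $x_0=s_0^{2p}>0$ be small and good. The triangle
$$\{x_0+\xi:\ |\operatorname{Re}\xi|\le\operatorname{Im}\xi\le x_0/2\}$$
lies in $\mathcal G$, and its interior meets $\mathbb D$. So $D=0$ on it.

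Estimate (13) holds on the disc of radius $x_0^2/(Cn^4)$ about each point of the triangle. By Cauchy's estimates, $Z$ is therefore smooth along the vertical segment, up to and including $x_0$.

Thus $Z(x_0)$ is a real analytic invariant torus. The Taylor series of $Z$ at $x_0$ is a formal family of invariant tori around it. The member with frequency $\omega+x$ has action $I_s(1+D)=I_s$ in the original variables, and $B'(I_s)=\omega+x$.

Straighten the torus $Z(x_0)$ by the time-periodic symplectic change
$$(\theta,y)\mapsto\Big(\theta+u,\ v+\frac y{1+u_\theta}\Big).$$
The correction to the Hamiltonian caused by the time dependence is affine in $y$. Since $y=0$ is now invariant with frequency $\omega+x_0$, the new Hamiltonian is
$$(\omega+x_0)y+x_0h(y,s_0)+\tilde f,\qquad\tilde f=O(y^2),\quad|\tilde f|\le Cs_0^{15p},$$
on a complex domain independent of $x_0$.

Its twist is nonzero. By (U), the formal family above determines the relation between action and frequency in its Birkhoff normal form. That normal form is therefore exactly $(\omega+x_0)y+x_0h(y,s_0)$.

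Perform three Birkhoff steps. Since $x_0$ is good, each step multiplies the bound on $\tilde f$ by at most $Cx_0^{-2}=Cs_0^{-4p}$, on a smaller fixed domain. We obtain $\tilde f=O(y^5)$ and $|\tilde f|\le Cs_0^{3p}\le x_0$.

Proposition 1 now applies with $\varepsilon=x_0$, and with $C_0$ independent of $x_0$. It gives an analytic symplectic conjugacy between $F$ and $T_B$ on an annulus. The circles of this annulus have rotation numbers $\omega+x$ for all $|x-x_0|<c_2x_0$, where $c_2>0$ is independent of $x_0$. By the measure estimate for good points, these intervals cover an interval $(0,x_1)$.

In each annulus, the circle with rotation number $\omega+x$ has action $I_s$. Circles with different rotation numbers are disjoint, so they are nested in order of action. It follows that two annuli have the same circle for each rotation number they share.

The conjugacies thus differ on overlaps only by shifts in $\theta$, and they agree once centred. The circles $Z(x_0)$ shrink to the origin, so the annuli fill a punctured neighbourhood. This proves Theorem B(1). ∎

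## 6. Proof of Theorem C

We insert resonances at negative values of $I$, where the real dynamics cannot see them. The following potentials make them invisible to the normal form as well.

**Lemma 4.** *For every $R>1$ there is a $2\pi$-periodic holomorphic function $V$ on $|\operatorname{Im}\phi|<R$ such that*
$$V(\bar\phi+\pi)=\overline{V(\phi)},\qquad\int_0^{2\pi}V^n\,d\phi=0\quad\text{for all }n\ge1,$$
*and $V$ has a nondegenerate critical point in $|\operatorname{Im}\phi|<1$.*

**Proof.** Work on $\mathbb C/2\pi\mathbb Z$. Put $\iota(\phi)=\bar\phi+\pi$ and $g^*=\overline{g\circ\iota}$. The closed curve
$$\gamma:\ \operatorname{Im}\phi=(2R+10)\sin\operatorname{Re}\phi$$
is $\iota$-invariant. Let $U_0$ and $U_1$ be the closed discs of radius $\frac12$ centred at $\pi/2$ and at $\phi_1=\pi/2+i(R+3)$.

By Runge's theorem, there is a trigonometric polynomial $V$ that approximates, within $\epsilon$,

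* $0$ on $\gamma$;
* $(\phi-\pi/2)^2$ on $U_0$;
* $e^{20i(\phi-\phi_1)}$ on $U_1$;
* the symmetric data on $\iota U_0$ and $\iota U_1$.

Averaging with $V^*$, we may assume $V=V^*$. For small $\epsilon$, some arc $\Sigma\subset U_1$ is mapped by $V$ once around the unit circle. Let $\mu$ be the probability measure on $\Sigma$ that corresponds to Haar measure.

For a real sequence $\beta\in\ell^1$, put
$$g_\beta(\phi)=\int_\Sigma\frac{\sum_{j\ge1}\beta_jV(\xi)^{-j}}{e^{i(\phi-\xi)}-1}\,d\mu(\xi).$$
This function has mean zero on $\mathbb T$. It is bounded by $C\|\beta\|_1$ on $\gamma$ and on $|\operatorname{Im}\phi|\le R+2$, with $C$ independent of $\epsilon$. Since $\Sigma$ lies between $\mathbb T$ and $\gamma$, the residue theorem gives
$$\int_{\mathbb T}V^ng_\beta=2\pi\beta_n+\int_\gamma V^ng_\beta .$$
Therefore
$$\int_{\mathbb T}V^n(1+g_\beta+g_\beta^*)=4\pi\beta_n+\int_\gamma V^n+2\operatorname{Re}\int_\gamma V^ng_\beta .$$
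The last two terms are real, and they are $O(\epsilon^n)$ and $O(\epsilon^n\|\beta\|_1)$ respectively. By the contraction principle, some $\beta$ with $\|\beta\|_1=O(\epsilon)$ makes the right side vanish for all $n\ge1$.

Let $\chi(\phi)$ be $\phi$ plus the mean-zero primitive of $g_\beta+g_\beta^*$. It commutes with $\iota$ and is $O(\epsilon)$-close to the identity on $|\operatorname{Im}\phi|\le R+2$. Then $V\circ\chi^{-1}$ has all the required properties. ∎

**Local models.** Complexify the plane, with coordinates $(z,w)$, and put
$$I=zw,\qquad\Omega_0=-i\,dz\wedge dw,\qquad\sigma(z,w)=(\bar w,\bar z).$$
The real plane is the fixed set of $\sigma$. We work in a fixed small ball, and define all models on a larger one.

Near a negative value of $I$, write $z=\sqrt{-I}\,e^{i\theta}$ and $w=-\sqrt{-I}\,e^{-i\theta}$. Then $\Omega_0=d\theta\wedge dI$ and $\sigma(\theta,I)=(\bar\theta+\pi,\bar I)$.

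Since $B$ is not linear, there are $a_n\uparrow0$ with $B''(a_n)\ne0$ and $B'(a_n)=p_n/q_n$, where $q_n$ is **odd**. Put $E_n(I)=B(I)-p_nI/q_n$. Choose small disjoint discs $|I-a_n|\le4\eta_n$ in $\operatorname{Re}I<0$, on which $a_n$ is the only critical point of $E_n$.

Over the $n$-th disc, $\operatorname{Im}\theta$ is bounded on our balls. So Lemma 4 provides $V_n$ such that
$$h_n=E_n(I)+\epsilon_nV_n(q_n\theta)$$
is defined there. The numbers $\epsilon_n>0$ will be chosen small.

Let $F_n$ be the time-$2\pi$ map of $h_n$ followed by the rotation through $2\pi p_n/q_n$. It tends to $T_B$ as $\epsilon_n\to0$. It commutes with $\sigma$ because $q_n$ is odd.

For $\eta_n/2\le|J-a_n|\le4\eta_n$, the equation $h_n(\theta,I)=E_n(J)$ has the solution
$$I=J+\sum_{j\ge1}c_j(J)\big(\epsilon_nV_n(q_n\theta)\big)^j .$$
By Lemma 4, the sum has mean zero in $\theta$. So it equals $\partial_\theta u$ for a periodic function $u(\theta,J)$ of mean zero.

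The generating function $\theta J+u$ defines a holomorphic symplectic map $\Phi_n$ close to the identity. It commutes with $\sigma$ and with the rotation, and $h_n\circ\Phi_n=E_n$. Hence $F_n\circ\Phi_n=\Phi_n\circ T_B$.

**Gluing.** Multiply $\Phi_n-\mathrm{id}$ by a smooth real cutoff function of $|I-a_n|$. This gives a smooth embedding $\Psi_n$ that commutes with $\sigma$, equals the identity for $|I-a_n|\le\eta_n$, and equals $\Phi_n$ for $|I-a_n|\ge2\eta_n$. On $|I-a_n|<3\eta_n$, set
$$F=\Psi_n^{-1}F_n\Psi_n,\qquad\Omega=\Psi_n^*\Omega_0 .$$
These equal $T_B$ and $\Omega_0$ where $|I-a_n|>2\eta_n$. Outside all these regions, set $F=T_B$ and $\Omega=\Omega_0$.

Choose $\epsilon_n$ so small that the $n$-th modification has $C^n$ norm at most $2^{-n}$. Then $F$ and $\Omega$ are smooth, and they agree with $T_B$ and $\Omega_0$ to infinite order at $0$. Near $0$ they satisfy
$$d\Omega=0,\quad\Omega\wedge\Omega=0,\quad\Omega\wedge\bar\Omega\ne0,\quad F^*\Omega=\Omega,\quad\sigma^*\Omega=\bar\Omega,\quad F\sigma=\sigma F.$$

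The first three relations imply that $\ker\Omega$ is an involutive complex distribution of rank two, complementary to its conjugate. By the Newlander–Nirenberg theorem [NN], it is the antiholomorphic tangent bundle of a complex structure. For this structure, $\Omega$ and $F$ are holomorphic and $\sigma$ is antiholomorphic.

Choose holomorphic Darboux coordinates, tangent to $(z,w)$, in which $\sigma$ keeps its form. In them, $F$ is the complexification of a real analytic area-preserving germ. We made no modification on the real plane, where $I\ge0$. So this germ is $C^\infty$ symplectically conjugate to $T_B$, and its normal form is $B$.

**No first integral.** The function $h_n$ has a nondegenerate critical point $\zeta_n$ with $I=a_n$ and $|\operatorname{Im}\theta|<1$. Its exponents are nonzero and $O(\sqrt{\epsilon_n})$. For small $\epsilon_n$, it is therefore a fixed point of $F^{q_n}$ without the eigenvalue $1$. The differential of any first integral vanishes at such a point.

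Suppose that $\mathcal J$ is a nonconstant analytic first integral, extended holomorphically. The two complex structures agree to infinite order at $0$, so the Taylor series of $\mathcal J$ involves only $z$ and $w$. This series is invariant under $T_B$, and $\omega$ is irrational. Hence it has the form $\mathcal J(0)+cI^k+\cdots$ with $c\neq0$.

At $\zeta_n$, both $|z|$ and $|w|$ are comparable to $|a_n|^{1/2}$. So $|d\mathcal J(\zeta_n)|$ is comparable to $|a_n|^{k-1/2}$ for large $n$, and in particular is nonzero. This contradiction proves Theorem C. ∎

## 7. Proof of Corollary D

If $B$ were convergent and nonlinear, Theorem B would give a circle of periodic points. We show that no such circle exists and that $B$ is not linear.

**Periodic points are isolated.** The $q$-periodic sequences form an analytic subset of $\mathbb C^q$. For the Hénon map, considering the largest $|x_j|$ shows that this set is bounded. It is therefore finite.

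For the standard map, $\kappa|\sin x_j|\le4|x|$ on this set, so $|\operatorname{Im}x|\le C\log(2+|x|)$. Hence $|\exp(-\sum x_j^2)|$ tends to zero at infinity on the set. On each irreducible component it attains a maximum, and so is constant. Each component is thus compact, and hence a point.

**$B$ is not linear.** Otherwise the recurrence has a formal solution $x_j=x(\theta+2\pi j\omega)$, where $x(\theta)=\sum X_k(a)e^{ik\theta}$, $X_{\pm1}=a$, and all other $X_k$ are $O(a^2)$. The first harmonic of the nonlinear term must then vanish.

For the standard map, that harmonic is $\kappa a^3/2+O(a^4)\ne0$.

For the Hénon map, put $\gamma=\cos2\pi\omega$ and $d_k=2\cos2\pi k\omega-2\gamma$. The equations are $d_kX_k=(x^2)_k$. They give
$$(x^2)_1=2\Big(\frac2{d_0}+\frac1{d_2}\Big)a^3+O(a^5)=\frac{2(4\gamma+1)}{d_0(2\gamma+1)}\,a^3+O(a^5).$$
This is nonzero unless $\gamma=-\frac14$. In that case $d_0=\frac52$, $d_2=-\frac54$ and $d_3=\frac{15}8$, so
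$$X_0=\tfrac45a^2+\tfrac{96}{125}a^4+\cdots,\qquad X_2=-\tfrac45a^2+\tfrac{896}{375}a^4+\cdots,\qquad X_3=-\tfrac{64}{75}a^3+\cdots.$$
Then
$$(x^2)_1=2(aX_0+aX_2+X_{-2}X_3)+\cdots=\tfrac{192}{25}a^5+\cdots\ne0 .\qquad∎$$

## References

[Be] P. Berger, *Analytic pseudo-rotations II: a principle for spheres, disks and annuli*, arXiv preprint, 2024.

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR Izv. 7 (1973).

[Br] A. D. Bruno, *Analytical form of differential equations*, Trans. Moscow Math. Soc. 25 (1971) and 26 (1972).

[CMS] C. Carminati, S. Marmi, D. Sauzin, *There is only one KAM curve*, arXiv:1104.2979.

[F] B. Fayad, *Lyapunov unstable elliptic equilibria*, J. Amer. Math. Soc. 36 (2023); arXiv:1809.09059.

[FF] G. Farré, B. Fayad, *Instabilities of invariant quasi-periodic tori*, J. Eur. Math. Soc. 24 (2022).

[G] X. Gong, *Existence of divergent Birkhoff normal forms of Hamiltonian functions*, arXiv:math/0307379.

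[K] R. Krikorian, *On the divergence of Birkhoff normal forms*, Publ. Math. IHÉS 135 (2022), 1–181; arXiv:1906.01096.

[KP] S. Kuksin, J. Pöschel, *On the inclusion of analytic symplectic maps in analytic Hamiltonian flows and its applications*, Seminar on Dynamical Systems, Birkhäuser, 1994.

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[LS] R. de la Llave, M. Saprykina, *Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation*, arXiv:2103.13535.

[N] A. S. Nikolaev, *Kato perturbation expansion in classical mechanics and an explicit expression for a Deprit generator*, arXiv preprint, July 2013.

[NN] A. Newlander, L. Nirenberg, *Complex analytic coordinates in almost complex manifolds*, Ann. of Math. 65 (1957).

[P] J. Pöschel, *Integrability of Hamiltonian systems on Cantor sets*, Comm. Pure Appl. Math. 35 (1982).

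[PM] R. Pérez-Marco, *Convergence or generic divergence of the Birkhoff normal form*, Ann. of Math. 157 (2003), 557–574.

[R] H. Rüssmann, *Über die Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Math. Ann. 169 (1967).

[S] C. L. Siegel, *Über die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Math. Ann. 128 (1954), 144–170.
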